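\documentclass{amsart}
\usepackage{amsmath,amssymb,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Tor}{Tor}
\numberwithin{equation}{section}

\begin{document}

\title[Artin's conjecture up to a constant]{Artin's conjecture on $p$-adic forms up to a constant factor,\\ via a Chevalley-Warning theorem of Hall type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every degree $d$ we show that there is a constant $C$ such that any $r$ forms of degree at most $d$ over a $p$-adic field, in more than $Cr$ variables, have a common nontrivial zero. The dependence on $r$ is optimal. Earlier bounds had order $r^2$ for quadratic and cubic forms and order $r^{2^{d-1}}$ in general. The main tool is a version of the Chevalley-Warning theorem in which the count of variables is replaced by a Hall condition on ranks.
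\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, and a $p$-adic field is a finite extension of $\Q_p$. For a field $K$, let $v_{d,r}(K)$ be the least $v$ such that any $r$ homogeneous polynomials over $K$ of positive degrees at most $d$, in more than $v$ variables, have a common nontrivial zero.

\subsection{From finite fields to $\bm p$-adic fields}
Our starting point is the following theorem.

\begin{theorem}[Chevalley-Warning \cite{Ch35}, \cite{War35}]
If polynomials over a finite field $\F_q$ of characteristic $p$ have degrees summing to less than the number of variables, then the number of their common zeros is a multiple of $p$.
\end{theorem}

Hence $v_{d,r}(\F_q)\le dr$. The congruence has been refined in many ways; see Baoulina, Bishnoi and Clark \cite{BBC19} and the references there. These refinements do not tell us whether some zero lifts to characteristic $0$. Artin conjectured that $v_{d,r}(\Q_p)=d^2r$, and Lang \cite{La52} proved the analogue for $\F_q((t))$. Ax and Kochen \cite{AK65} proved the conjecture when $p$ is large in terms of both $d$ and $r$. But Terjanian \cite{Te66} showed that it is false in general, and by Arkhipov and Karatsuba \cite{ArK81} it can fail by a factor almost exponential in $d$. This leaves a basic question:
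\begin{itemize}
\item[(Q)] For fixed $p$ and $d$, does $v_{d,r}(\Q_p)$ at least grow linearly in $r$?
\end{itemize}
Brauer \cite{Br45} proved that $v_{d,r}(\Q_p)$ is finite, and Wooley \cite{Wo98} obtained the bound $(rd^2)^{2^{d-1}}$. For systems of quadratic forms Leep \cite{Le84} obtained $2r^2+2r$. For systems of cubic forms, after work of Schmidt \cite{Sc82} and Dietmann, the best bound is $30r^2$, due to Dietmann and Wooley \cite{DW26}. See \cite{HB10} for a survey. Our main result answers (Q) in every degree and for every prime.

\begin{theorem}\label{MAIN}
For every prime $p$ and every $d\ge1$ there is a constant $C(d,p)$ such that $v_{d,r}(K)\le C(d,p)\,r$ for every $p$-adic field $K$ and every $r\geq 1$.
\end{theorem}

\begin{remark}
Norm forms give $v_{d,r}(K)\ge d^2r$, so Theorem~\ref{MAIN} determines the order of growth in $r$. Our constant is enormous, and we obtain nothing new for a single form.
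\end{remark}

A linear bound, unlike a superlinear one, passes to function fields.

\begin{cor}
If $L$ has transcendence degree $i$ over $\Q_p$, then $v_{d,r}(L)\le C(d,p)\,d^{\,i}r$.
\end{cor}
\begin{proof}
We argue as in \cite{La52}. A bound $v_{d,r}\le Cr$ for all $r$ passes to a finite extension, since restriction of scalars multiplies the numbers of forms and of variables by the same factor. It passes to $L(t)$ with $Cd$ in place of $C$: unknown polynomials of degree $s$ give $n(s+1)$ variables and $r(ds+O(1))$ forms.
\end{proof}

\subsection{A Hall condition}
Let $\Gamma$ be the divided power algebra over $\F_p$. It has a basis of monomials $\prod_i\gamma_{a_i}(t_i)$, where $\gamma_a(t)$ plays the role of $t^a/a!$. An integer-valued polynomial of degree $e$ is an integral combination of products $\prod_i\binom{t_i}{a_i}$. Its \textbf{leading form} is the corresponding combination of the monomials of degree $e$, taken modulo $p$. Leading forms multiply, and $\binom Pa$ has leading form $\gamma_a(g)$ if $P$ has leading form $g$. For $p>e$ this is the usual leading form.

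A \textbf{system} $\fa$ is a list of homogeneous elements of $\Gamma$ of positive degree. We identify it with the graded vector space that has the list as a basis. We write $|\fa|$ for its dimension, and $\fa_e$ and $\fa_{<e}$ for its parts of degree $e$ and of degree less than $e$. The ideal $(\fa)$ is generated by all $\gamma_a(g)$ with $g\in\fa$ and $a\ge1$. For an element or space $H$ of degree $e$ and a system $\fb$, the \textbf{rank} $\rk(H\mid\fb)$ is the least $|S|$ such that $S$ is a system of degree less than $e$ and $H\subseteq(\fb,S)$; it is $\infty$ if there is no such $S$. We call $\fa$ \textbf{$\bm C$-stable} if
\[
\rk(H\mid\fa_{<e})\ge C\dim H\qquad\text{for all $e$ and all subspaces }H\subseteq\fa_e .
\]

\begin{theorem}\label{HALL}
For all $p$, $d$ and $M$ there is a constant $C$ with the following property. If integer-valued polynomials $P_1,\dots,P_r$ of degrees between $1$ and $d$ have a $C$-stable system of leading forms, then $(P_1,\dots,P_r)\colon\Z^n\to(\Z/p^M\Z)^r$ is surjective.
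\end{theorem}

The point is that $C$ does not depend on $r$. Exponential sums give surjectivity when every nonzero combination has rank large compared with $r$, whereas here a combination may have bounded rank. In the diagonal case this is the difficulty in the additive basis conjecture, which was recently settled by Yu \cite{Yu25} for $p=3$ and by Keevash \cite{Ke26} and Zhou in general.

\subsection{Outline of the paper}
Our rank is a divided power version of Schmidt's $h$-invariant \cite{Sc85}, the strength of \cite{AH20}, taken relative to a system as by Lampert and Ziegler \cite{LZ21}. Following Chevalley, we deduce Theorem~\ref{HALL} from the nonvanishing of a product. The idea of proving such a nonvanishing by induction on generic subspaces goes back to Yu's treatment of linear forms. Section~3 adapts Tate's resolution \cite{Ta57}, Dade's lemma \cite{Da78}, \cite{AB00} and Weyl differencing to a range of degrees. Lemma~\ref{DESC} is related to the linear bound for partition rank of Chen and Ye \cite{CY26}, which we do not use. The minimal models of \S8 extend those of \cite{Sc82} and \cite{DW26} by allowing nonlinear auxiliary variables.

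In \S2 we state two structural results, Theorems~\ref{REG} and~\ref{FREE}. After the preparations of \S3, they are proved by a joint induction in \S4 and \S5. Theorem~\ref{HALL} is proved in \S6, and Theorem~\ref{MAIN} in \S7 and \S8.

\section{Regularity and Freeness}

Fix $p$, $d$ and an integer $D\ge d$. The letter $c$ denotes a positive constant depending only on these, not always the same one. \emph{Sufficiently stable} means $C$-stable for a suitable such constant $C$, fixed when the statement in question is proved.

The ground field $k$ is $\F_p$ or $\overline{\F}_p$. The variables of $\Gamma$ may now have any positive degrees, and we adjoin new variables freely. A \textbf{form} is a homogeneous element of degree between $1$ and $d$. A \textbf{product} means a product of two elements of positive degree. Every element of positive degree has divided powers, and its $p$th power is zero. The ideal $(\fa)^{[a]}$ is generated by the $\prod_i\gamma_{a_i}(g_i)$ with $g_i\in\fa$ and $\sum a_i\ge a$. A \emph{subsystem} is a graded subspace, and $\fa\cup\fb$ is the direct sum.

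Sometimes the variables also carry integer \textbf{weights}. From now on \emph{homogeneous} refers to the weights, and $\ini(f)$ is the part of $f$ of lowest weight. A homogeneous system is \emph{homogeneously $C$-stable} if the stability condition holds when $H$ and $S$ are required to be spanned by homogeneous forms.

Over $\overline{\F}_p$, let $Z_\tau$ be the Zariski closure of the constructible cone of forms $f$ of degree $e$ with $\rk(f\mid\fa_{<e})\le\tau$. We call $\fa$ \textbf{$\bm{(C,t)}$-regular} if for all $e$ and $\tau$ the preimage of $Z_\tau$ in $\fa_e$ is zero or has dimension at most $(\tau-t)/C$. For $t\geq0$ such a system is $C$-stable, and its nonzero members have rank greater than $t$. Cutting these cones with generic subspaces shows:
\begin{equation}\label{GEN}
\text{a generic subsystem of codimension $s$ in each degree is $(C,t+Cs)$-regular.}
\end{equation}

The \textbf{digits} of a form $g$ are the elements $\gamma_{p^a}(g)$, $a\geq0$, of degree at most $D$. In the abstract divided power algebra on the space $\fa$, the digits of a basis generate a subalgebra $A(\fa)$. It is independent of the basis, and it is a polynomial ring on these digits modulo their $p$th powers. Let $\Gamma_\fa$ be the quotient of $\Gamma$ by the digits of $\fa$. It agrees with $\Gamma/(\fa)$ in degrees at most $D$.

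A graded module $N$ over $A$ is \textbf{$\bm n$-free} if $\Tor_1^A(N,k)$ vanishes in degrees at most $n$. Then $N$ agrees with a free module in those degrees. We call $\fa$ $n$-free if $\Gamma$ is $n$-free over $A(\fa)$. Equivalently, for a subsystem $\fb$ with complement $\fc$, the system $\fb$ is $n$-free and $\Gamma_\fb$ is $n$-free over $A(\fc)$.

\begin{theorem}\label{REG}
For every $C$ there is $C'$ such that every $C'$-stable system over $k$ is $(C,C)$-regular over $\overline{\F}_p$. The same holds for homogeneously $C'$-stable systems.
\end{theorem}

\begin{theorem}\label{FREE}
There is a constant $\Lambda$ such that every $(\Lambda,t)$-regular system with $t\ge\Lambda$ is $t/\Lambda$-free.
\end{theorem}

Together they show that sufficiently stable systems are $d$-free. We produce stable systems as follows. Given $C\ge1$, let a form of degree $e$ have \textbf{price} $w_e=(2C)^e$.

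\begin{lemma}\label{PRICE}
\textup{(a)} For every system $\fb$ there is a $C$-stable system $\fc$, of no greater price or degree, with $(\fb)\subseteq(\fc)$.

\textup{(b)} Let $\fa$ be $C'$-stable with $C'\ge2dw_d$. Let $\fc$ be $C$-stable, with $(\fa)\subseteq(\fc)$ and price exceeding that of $\fa$ by at most $t$. Without changing its ideal or its stability, we may take $\fc=\fa'\cup S$, where $|S|\le2t$ and $\fa'\subseteq\fa$ has codimension at most $d|S|/C'$.

Both parts have homogeneous versions.
\end{lemma}
\begin{proof}
(a) If $H\subseteq(\fb_{<e},S)$ violates stability, replace $H$ by $S$. This lowers the price.

(b) Let $H_e$ be the space of members of $\fa_e$ lying in $(\fc_{<e})$, and let $\fa'_e$ be a complement. Modulo $(\fc_{<e})$ we can exchange $\fa'_e$ into $\fc_e$. Let $S$ be what remains of $\fc$. Then $H_e\subseteq(\fa_{<e},S_{<e})$, so $\dim H_e\le|S|/C'$. Comparing prices gives $|S|\le t+dw_d|S|/C'$.
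\end{proof}

\section{Freeness in a Range of Degrees, following Tate and Dade}

Here $k=\overline{\F}_p$, and modules are nonnegatively graded with finite-dimensional pieces. All operators commute, have degree between $1$ and $D$, and have $p$th power zero.

For operators $\xi_1,\dots,\xi_s$ on $N$, the \emph{Tate complex} is obtained by adjoining to $N$ exterior variables $w_i$ and divided power variables $Y_i$, of homological degrees $1$ and $2$, with $\partial w_i=\xi_i$ and $\partial Y_i=\xi_i^{p-1}w_i$. Its homology $H_*(N;\xi_1,\dots,\xi_s)$ is $\Tor_*(N,k)$ over $k[\xi_i]/(\xi_i^p)$. The same recipe computes $\Tor$ over any complete intersection, with one exterior variable for each generator and one divided power variable for each relation \cite{Ta57}.

For a single $\xi$ of degree $\delta$, the module $N$ is a sum of Jordan blocks. Let $\beta(\xi,N)$ be the least degree of a generator of a block of length less than $p$. For $j\ge1$, the group $H_j(N;\xi)$ vanishes in degrees at most $\beta$, and the lowest degree of $H_{2j}(N;\xi)$ is $\beta+jp\delta$. For a form $f$, let $\beta(f\mid\fb)$ be the minimum of $\beta(\xi,\Gamma_\fb)$ over the digits $\xi$ of $f$.

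\begin{lemma}\label{LIP}
If $\xi'=\xi+\sum_{i=1}^sa_ib_i$, then $\beta(\xi',N)\ge\beta(\xi,N)-cs$.
\end{lemma}
\begin{proof}
Regard $\xi,a_i,b_i$ as the variables of a polynomial ring $Q$. We have $\xi'^p=\xi^p+\sum a_i^pb_i^p$, and $b_i^p$ kills $N$. So Tate's complexes for $N$ over $Q/(\xi^p)$ and over $Q/(\xi'^p)$ coincide. Call their homology $T_*$. It is obtained from the Tate complex of $\xi'$, or from that of $\xi$, by $2s$ mapping cones along operators of positive degree. By the first description, the lowest class of $H_{2s+2}(N;\xi')$ survives in $T_{2s+2}$. By the second, $T_{2s+2}$ vanishes in degrees at most $\beta(\xi,N)$.
\end{proof}

\begin{lemma}\label{DADE}
If every nonzero linear combination $\xi$ of operators of equal degree among $\xi_1,\dots,\xi_s$ has $\beta(\xi,N)\ge n$, then $N$ is $(n-cs)$-free over $k[\xi_i]/(\xi_i^p)$.
\end{lemma}
\begin{proof}
Put $u=\xi_1$. By induction it suffices to show that $\beta(\xi,N/uN)\ge n-c$ for every such combination $\xi$ of $\xi_2,\dots,\xi_s$. In degrees at most $n$ we have $H_*(N/uN;\xi)=H_*(N;u,\xi)$, which we call $H_*$.

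Let $\zeta$ be a nonzero combination of $\partial/\partial Y_u$ and $\partial/\partial Y_\xi$, involving only one of them if $\deg u\ne\deg\xi$. It maps the Tate complex onto itself. Its kernel is Tate's complex over $k[u,\xi]/(\eta^p)$ for a nonzero combination $\eta$ of $u$ and $\xi$. This kernel is a mapping cone on the Tate complex of $\eta$, so it has no homology in homological degrees $3$ and $4$ and degrees at most $n$. Thus every such $\zeta\colon H_4\to H_2$ is bijective in that range.

Suppose $H_2\ne0$ in some degree at most $n-pD$, and look at the lowest one. If $\deg u\ne\deg\xi$, the two maps give different values for the lowest degree of $H_4$. If $\deg u=\deg\xi$, we have a pencil of bijections between nonzero finite-dimensional spaces. Both are impossible.
\end{proof}

\begin{cor}\label{FORMS}
\textup{(a)} If $f'-f$ is a sum of $s$ products modulo $(\fb)$, then $\beta(f'\mid\fb)\ge\beta(f\mid\fb)-cs$.

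\textup{(b)} Let $\fb$ be $n$-free. Suppose $\beta(\chi\mid\fb)\ge n$ for every form $\chi=\chi_0+\gamma_p(\chi_1)+\gamma_{p^2}(\chi_2)+\cdots$ with $\chi_i\in\fc$ and $\chi_0\ne0$. Then $\fb\cup\fc$ is $(n-c|\fc|)$-free.
\end{cor}
\begin{proof}
(a) Corresponding digits differ by a sum of $s$ products, since $\gamma_a(fg)=f^a\gamma_a(g)$. (b) Each combination of digits of $\fc$ of equal degree differs from a digit of some such $\chi$ by at most $c|\fc|$ products. Apply Lemmas~\ref{LIP} and~\ref{DADE}.
\end{proof}

Note that $\rk(\chi\mid\fb)\ge\rk(\chi_0\mid\fb)-d$ in (b). If the variables have weights, filtering the Tate complex gives the following, where $\ini\fc$ consists of the initial forms of a basis:
\begin{equation}\label{SEMI}
\text{if $\ini\fc$ is $n$-free and $\beta(\ini f\mid\ini\fc)\ge n$, then $\beta(f\mid\fc)\ge n-c$.}
\end{equation}

\begin{lemma}\label{WEYL}
Let $\fc$ be an $n$-free system in variables $x$, and let $f$ be a form in $x$ and further variables $u$. Put $g=\sum_vh_v\,\partial f/\partial u_v$, with new variables $h_v$. If $\beta(g\mid\fc)\ge n$, then $\beta(f\mid\fc)\ge n/c-c$.
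\end{lemma}
\begin{proof}
Let $N=\Gamma(x,u)_\fc$. Write $N\otimes N$ in the variables $(x,u)$ and $(x+y,u+h)$, and put $W=f(x+y,u+h)-f(x,u)$. The tensor square of a non-free Jordan block has dimension prime to $p$, so it is not free. With Lemma~\ref{LIP}, this shows that some digit $\xi$ of $W$ has $b:=\beta(\xi,N\otimes N)\le2\beta(f\mid\fc)+c$.

Let $N_1=\Gamma(x,u,y,h)_{\fc(x)}$ and $\fc'=\fc(x+y)-\fc(x)$. Then $N_1$ is $n$-free over $A(\fc')$, with quotient $N\otimes N$. Let $\mathcal K$ be the Tate complex of $N_1$ for $\xi$ and the digits of $\fc'$. In degrees at most $n$ it maps quasi-isomorphically onto the Tate complex of $\xi$ on $N\otimes N$.

Give $x$ and $u$ weight $0$, give $h$ weight $1$, and give $y$ weight $\omega=pD$. Then $\ini\xi$ is a digit of $g$, of some weight $q\le D$, and the digits of $\fc'$ have weight at least $\omega$. Filter $\mathcal K$ by giving the variables $w,Y$ the weights $q,pq$ for $\xi$, and $\omega,p\omega$ for each digit of $\fc'$.

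Let $j=b+1$, and suppose that $b+jp\deg\xi\le n$. In this degree $H_{2j}(N\otimes N;\xi)\ne0$, and every chain of that complex in this bidegree has weight at most $\omega b+jpq<2j\omega$. Hence $H_{2j}(\operatorname{gr}\mathcal K)$ has a nonzero class of weight less than $2j\omega$. But $\ini\xi$ acts freely on $N_1$ in this range. So $H_{2j}(\operatorname{gr}\mathcal K)$ is a subquotient of the part of homological degree $2j$ in the variables belonging to $\fc'$, which has weight at least $2j\omega$. This contradiction shows that $n\le c(b+1)$.
\end{proof}

\begin{lemma}\label{BASE}
Let $g=\sum_vh_vB_v$ be a form, where the variables $h_v$ do not occur in $\fc$ or in the $B_v$. If $\fc$ together with $\tau$ of the $B_v$ is $n$-free, then $\beta(g\mid\fc)\ge\min(n,\tau/c)-c$.
\end{lemma}
\begin{proof}
By \eqref{SEMI} we may discard the other terms. In degrees at most $n$, the module is then a sum of shifts of $\bigotimes_vV_v$, where $V_v=A(B_v)\otimes\Gamma(h_v)$. The Hopf algebra $A(g)$ acts diagonally. It has basis $\gamma_a(g)$, $a<P$, for some $P\le pD$.

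On a tensor product of $P$ factors we have $\gamma_{P-1}(g)\cdot1\ne0$. So $1$ generates a free submodule. This splits off because $A(g)$ is self-injective, and the complement lies in degrees at least $1$. The tensor product of a free module with any module is free. Hence $\bigotimes_vV_v$ is the sum of a free module and a module lying in degrees at least $\lfloor\tau/P\rfloor$.
\end{proof}

\section{Proof of Theorem~\ref{REG}}

We use induction on the degree. Fix $e\le d$, and assume that Theorems~\ref{REG} and~\ref{FREE} and all the results of this section hold in degrees less than $e$. In degree $0$ there is nothing to prove.

\subsection{Limits}

\begin{lemma}\label{LIMIT}
Let $O=k[[\varpi]]$, or let $O=k[\varpi]$ with $\varpi$ of weight $-1$ and all data homogeneous. Let $\fa$ and $S$ be systems of degree less than $e$ over $O$, and suppose the reduction $\bar\fa$ is sufficiently stable (homogeneously, in the second case). Then there is a system $S_0$ over $k$, of degree less than $e$ and with $|S_0|\le c|S|$, such that $\bar f\in(\bar\fa,S_0)$ whenever $f$ is a form of degree $e$ over $O$ that lies in $(\fa,S)[1/\varpi]$. In the second case $S_0$ is homogeneous.
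\end{lemma}
\begin{proof}
Choose $M\ge1$ with $\varpi^{M-1}f\in(\fa,S)$ for all these $f$. A \emph{presentation} consists of two things.
\begin{itemize}
\item New variables $z$ of degrees less than $e$, each having a form over $O[1/\varpi]$ as its value. There is one variable $z_g$ of value $g/\varpi^M$ for each $g$ in a basis of $\fa\cup S$. The others are called \emph{auxiliary}, and $N_i$ of them have degree $i$.
\item For each $i$, a column $G_i-A_iz^{(i)}$ of \emph{relations} of degree $i$ over $O$ that vanish on the values. Here $z^{(i)}$ lists the new variables of degree $i$, these do not occur in $G_i$, and $A_i$ is square with $\det A_i\ne0$.
\end{itemize}
The relations $g-\varpi^Mz_g$ form a presentation. Fix $C$ such that (homogeneously) $C$-stable systems of degree less than $e$ are $d$-free. Take a presentation that minimizes the cost $\sum w_i\ord_\varpi\det A_i$, and subject to this minimizes $N=\sum N_i$. Let $\fr$ be its system of relations.

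The system $\bar\fr$ is $C$-stable. Otherwise some $H\subseteq\bar\fr_i$ lies in $(\bar\fr_{<i},S')$ with $|S'|<C\dim H$. Adjoin a variable $z'$ and a relation $\tilde s-\varpi z'$ for a lift $\tilde s$ of each basis element of $S'$. Modulo relations of lower degree, we can then divide $\dim H$ relations of degree $i$ by $\varpi$. This lowers the cost.

So $\bar\fr$ is $d$-free. In degrees at most $e$, the ideal $(\fr)$ is therefore an $O$-direct summand, and it is the whole kernel of evaluation. Each $f$ has the same value as a multiple of $\varpi$, so $\bar f\in(\bar\fr)$.

Let $n_i$ be the dimension of the space of members of $\bar\fa_i$ that lie in $(\bar\fr_{<i})$, and put $n=\sum n_i$. For $g$ running through lifts of a basis of a complement, the relations $g-\varpi^Mz_g$ can be exchanged into $\fr$ without changing its ideal or its cost. There remain $N_i+n_i+|S_i|$ other relations of degree $i$. Let $S_0$ consist of their reductions at $z=0$. Then $\bar f\in(\bar\fa,S_0)$. If $\bar\fa$ is $C'$-stable, we also get $n_i\le|S_0|/C'$.

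It remains to bound $N$. No auxiliary variable occurs linearly with a unit coefficient in a relation, since we could eliminate it at no cost. Substitute $z=\varpi^{-(2i-1)}z'$ for every auxiliary variable of degree $i$. The remaining relations of degree $i$ become integral after multiplication by $\varpi^{2i-2}$. This changes $\ord_\varpi\det A_i$ by $(2i-2)(n_i+|S_i|)-N_i$. By minimality, $N\le c(n+|S|)$. Thus $|S_0|=N+n+|S|\le c|S|+c|S_0|/C'$, which suffices for large $C'$.
\end{proof}

\begin{cor}\label{INIT}
\textup{(a)} Let $\fa$ and $S$ have degree less than $e$, and let $\ini\fa$ be homogeneously sufficiently stable. Then there is a homogeneous $S_0$ of degree less than $e$, with $|S_0|\le c|S|$, such that $\ini f\in(\ini\fa,S_0)$ for all $f\in(\fa,S)$ of degree $e$.

\textup{(b)} If $\fa_{<e}$ is sufficiently stable, every $f\in Z_\tau$ of degree $e$ has $\rk(f\mid\fa_{<e})\le c\tau$.

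\textup{(c)} For large $C$, a homogeneously $C$-stable system of degree at most $e$ is $C/c$-stable.
\end{cor}
\begin{proof}
For (a), scale each variable by $\varpi$ raised to its weight. For (b), take an arc through $f$ whose generic point has rank at most $\tau$, and pass to a finite extension of $\overline{\F}_p((\varpi))$. For (c), apply (a) and replace $H$ by its space of initial forms.
\end{proof}

The same statements hold for multigradings, since a generic linear functional separates the finitely many multidegrees that occur.

\subsection{Derivatives}
Until \S4.4 we take $k=\overline{\F}_p$. Suppose each variable has a weight between $0$ and its degree. For each variable $u$ of positive weight, adjoin a variable $h_u$ of the same degree and weight, and put $\partial=\sum h_u\,\partial/\partial u$. For a homogeneous system $\fa$, let $\Delta\fa$ consist of $\fa$ and the forms $\partial g$, for $g\in\fa$ of positive weight.

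\begin{lemma}\label{DER}
If $\fa_{<e}$ is sufficiently stable and $f$ is homogeneous of degree $e$ and positive weight, then $\rk(f\mid\fa)\le c\,\rk(\partial f\mid\Delta\fa)$.
\end{lemma}
\begin{proof}
Let $t=\rk(\partial f\mid\Delta\fa)$. After subtracting a member of $\fa_e$ from $f$, we may assume that $\fa$ has degree less than $e$. Split the $t$ forms into components, by weight and by degree in $h$. A component linear in $h$ occurs multiplied by a form free of $h$, and we replace it by that form. Thus $\partial f\in(\Delta\fa,S)$, where $S$ is homogeneous and free of $h$, and $|S|\le ct$. By Lemma~\ref{PRICE}, we may enlarge $S$ by a constant factor so that $(\fa,S)=(\fc)$, with $\fc$ homogeneous and so stable that $\Delta\Delta\fc$ is $d$-free. Here we use Corollary~\ref{TAN}(b) in lower degrees. We show that $f\in(\fc)$.

Work modulo the members of $\fc$ of weight zero. Let $g_i$ be the other members, and write $g^{[\alpha]}=\prod\gamma_{\alpha_i}(g_i)$. Suppose that $\partial f$ has order at least $a\ge1$ in the $g_i$ and $\partial g_i$. Then, up to terms of higher order,
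\[
\partial f=\sum_{|\alpha|=a}\Bigl(g^{[\alpha]}\theta_\alpha+\sum_{i:\,\alpha_i>0}g^{[\alpha-e_i]}\,\partial g_i\,f_{\alpha,i}\Bigr),
\]
with $\theta_\alpha$ linear in $h$ and $f_{\alpha,i}$ free of $h$. Apply the derivation $\partial'$ of the second $\Delta$. The form $\partial'\partial f$ is symmetric under exchanging $\partial$ and $\partial'$, and freeness allows us to compare coefficients in order $a$. The coefficients of $g^{[\alpha-e_i-e_j]}\partial g_i\,\partial'g_j$ show that $f_{\alpha,i}$ is congruent modulo $(\fc)$ to an element $f_\alpha$ independent of $i$. The coefficients of $g^{[\alpha-e_i]}\partial'g_i$ show that $\theta_\alpha\equiv\partial f_\alpha$ modulo $(\Delta\fc)$. Hence $\partial(f-\sum g^{[\alpha]}f_\alpha)$ has order at least $a+1$.

Repeating this, we reach $\partial f=0$. A divided power polynomial in the $u$ with no constant term and with zero derivative is zero.
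\end{proof}

\subsection{Linear spaces of low rank}
Fix $C_0$ large enough for everything proved so far, and for Lemma~\ref{PRICE}(b) to produce systems that are stable enough for Lemma~\ref{DER}. Call a system \textbf{$\bm T$-robust} if it is $(C_0,T)$-regular.

\begin{lemma}\label{ADD}
Let $\fb$ be $(C,T)$-regular, with $C\ge C_0$ and $T\geq0$. If $\fs$ has degree at most $e$ and its nonzero members have rank at least $cT$ relative to $\fb$, then $\fb\cup\fs$ is $(C,T-(C+1)|\fs|)$-regular.
\end{lemma}
\begin{proof}
The cone $Z_\tau$ for $\fb\cup\fs$ lies in the cone $Z_{\tau+|\fs|}$ for $\fb$. If $\tau+|\fs|<T$, the latter contains no nonzero member of $\fb\cup\fs$, by Corollary~\ref{INIT}(b). In general, intersecting a closed cone with a subspace of codimension at most $|\fs|$ lowers its dimension by at most $|\fs|$.
\end{proof}

\begin{lemma}\label{APPROX}
Given $\kappa_1$, $\varepsilon>0$ and a function $F$, there is $\kappa_2$ with the following property. Let $t\ge1$, let $\fb$ be $\kappa_2t$-robust, and let $S$ have degree less than $e$, with $|S|\le\kappa_1t$. Then there are $\kappa\le\kappa_2$ and systems $\fs$, $S'$ of degree less than $e$ such that
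\[
S\subseteq(\fb,\fs,S'),\qquad|\fs|\le\kappa t,\qquad|S'|\le\varepsilon t,
\]
and every nonzero member of $\fs$ has rank greater than $F(\kappa)t$ relative to $\fb$.
\end{lemma}
\begin{proof}
Start with $\kappa=\kappa_1$. Suppose that in some degree the members of $S$ of rank at most $F(\kappa)t$ form a set of dimension greater than $\varepsilon t/d$. By Corollary~\ref{TAN}(a) in lower degrees, we can replace a subspace of that dimension by at most $cF(\kappa)t$ forms of lower degree. Do so, and increase $\kappa$ by $cF(\kappa)$.

The top degree is treated at most $d\kappa_1/\varepsilon$ times. Between two such steps, the next degree is treated a number of times bounded in terms of the current $\kappa$, and so on. So the process stops with $\kappa$ bounded. Now take for $\fs$ a generic subsystem of codimension $\lfloor\varepsilon t/d\rfloor$ in each degree, and for $S'$ a complement.
\end{proof}

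We will repeatedly use the following observation. Introduce a variable $u_s$ for each $s$ in a basis of $\fs$, and give these variables weight $1$ and all others weight $0$. An element of $(\fs)^{[a]}$ can be written $f(x,\fs)$ with $f\in(u)^{[a]}$. Let $g$ be the part of $f$ of weight $a\ge1$. If $g\in(\fb,\fs,\fs',S)$, where $\fb$ and $\fs'$ involve only $x$, then taking parts of weight $a$ and substituting $u=\fs$ gives
\begin{equation}\label{ORDER}
f(x,\fs)\in(\fs\cup\fs')^{[a+1]}+(\fb,S')\qquad\text{with }|S'|\le(d+1)|S|.
\end{equation}

\begin{lemma}\label{LS}
Let $\fb$ be sufficiently stable, of degree less than $e$, and let $H$ be a space of forms of degree $e$ whose generic member has rank $t$ relative to $\fb$. Then $\rk(H\mid\fb)\le ct$.
\end{lemma}
\begin{proof}
\emph{Claim.} There are constants $c_1$ and $C_1$ such that, if $\fb$ is $C_1$-stable, then adjoining at most $c_1t$ forms of degree less than $e$ lowers the generic rank to at most $t/2$.

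Grant this, and use prices for $C=C_1$. Among the $C_1$-stable systems $\fc$ of degree less than $e$ with $(\fb)\subseteq(\fc)$, choose one minimizing the price plus $4c_1w_d$ times the generic rank of $H$. By the Claim and Lemma~\ref{PRICE}(a), this generic rank is $0$. So $H\subseteq(\fc)$, and Lemma~\ref{PRICE}(b) finishes the proof.

Suppose the Claim fails, so that $t\geq1$. We choose constants in the following order. First take $\varepsilon_1\ll\varepsilon_2\ll\dots\ll\varepsilon_{e+1}=1/2$. Next take a large $m$. Then take $\kappa_{i,1}\ll\dots\ll\kappa_{i,e+1}$ for $i=m,m-1,\dots,1$, each large in terms of all earlier choices. Finally take $c_1$ and $C_1$.

Let $\fb^0$ be a generic subsystem of $\fb$ of codimension $t$ in each degree. By Theorem~\ref{REG} and \eqref{GEN}, it is $\kappa t$-robust with $\kappa$ as large as we please. We construct systems $\fb^i=\fb^{i-1}\cup\fs^i$ for $1\le i\le m$, adjoining at most $c_1t$ forms in all. At step $i$, let $\chi_i\in H$ be generic. Its rank relative to $\fb^{i-1}$ is greater than $t/2$ and at most $(d+1)t$. Let $a$ be maximal such that
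\[
\chi_i\in(S)^{[a]}+(\fb^{i-1},S'),\qquad|S|\le\kappa_{i,a}t,\qquad|S'|\le\varepsilon_at,
\]
for some $S,S'$ of degree less than $e$. Then $1\le a\le e$. Apply Lemma~\ref{APPROX} to $S$ to obtain $\fs^i$, with $F$ so large that by Lemma~\ref{ADD} the system $\fb^i$ is robust enough for the later steps. We get
\[
\chi_i\equiv f_i(x,\fs^i)\pmod{(\fb^{i-1},S'_i)},\qquad f_i\in(u^i)^{[a]},\qquad|S'_i|\le2\varepsilon_at .
\]
Let $g_i$ be the part of $f_i$ of degree $a$ in the variables $u^i$. By \eqref{ORDER} and the maximality of $a$,
\begin{equation}\label{ESS}
\rk(g_i\mid\fb^m\cup\fs')\ge\varepsilon_{a+1}t/(2d+2)
\end{equation}
for every system $\fs'$ in the variables $x$ with $|\fs'|\le cmt$.

Choose a set $I$ of at least $m/d$ indices with the same $a$, and integers $\omega_i>0$ with $\omega_{i-1}>d\omega_i$. Over $k[[\varpi]]$, consider the system consisting of $\fb^0$ and the forms $\fs^i-\varpi^{\omega_i}u^i$. Its reduction is $\fb^m$. Modulo this system and the $S'_i$, the form $\sum_{i\in I}\varpi^{-a\omega_i}\chi_i$ is congruent to an integral form with reduction $\sum_{i\in I}g_i$. After scaling it specializes to one of the generic $\chi_i$, so its rank relative to $\fb^0$ is at most $(d+1)t$ over a finite extension of $k((\varpi))$. Lemma~\ref{LIMIT} gives
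\[
\rk\Bigl(\sum_{i\in I}g_i\Bigm|\fb^m\Bigr)\le c\sigma,\qquad\text{where }\sigma=t+|I|\varepsilon_at .
\]

Differentiate such a representation with respect to the variables $u^i$. All the forms $\partial g_i$, $i\in I$, then lie in the ideal generated by $\fb^m$ and the $c\sigma$ forms together with their cofactors. Grade by the degree in each group $(u^i,h_{u^i})$. By Corollary~\ref{INIT}(a) we may take these $c\sigma$ forms to be multihomogeneous. Let $\fs'$ consist of those of multidegree zero, enlarged by Lemma~\ref{PRICE} so that $(\fb^m,\fs')$ is generated by a system stable enough for Lemma~\ref{DER}. Let $\sigma_i$ be the number of the others that involve only the $i$th group. Setting the other groups to zero and using Lemma~\ref{DER}, we get $\rk(g_i\mid\fb^m\cup\fs')\le c\sigma_i$. Since $\sum\sigma_i\le c\sigma$, the bound \eqref{ESS} gives $|I|\varepsilon_{a+1}\le c(1+|I|\varepsilon_a)$. This contradicts the choice of constants.
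\end{proof}

\begin{cor}\label{TAN}
\textup{(a)} Let $\fb_{<e}$ be sufficiently stable, and let the nonzero members of $\fb_e$ have rank greater than $c\tau$ relative to $\fb_{<e}$. Let $V$ be a space of forms of degree $e$ in which the members of rank at most $\tau$ relative to $\fb$ form a set of dimension $\eta$. Then $V$ has a subspace $H$ of dimension $\eta$ with $\rk(H\mid\fb)\le c\tau$.

\textup{(b)} For large $C$, if $\fa$ is homogeneous, $C$-stable and of degree at most $e$, then $\Delta\fa$ is $C/c$-stable.
\end{cor}
\begin{proof}
(a) The members of $V\oplus\fb_e$ of rank at most $\tau$ relative to $\fb_{<e}$ contain a smooth variety of dimension $\eta$. A tangent vector to it is a limit of forms of rank at most $2\tau$. By Corollary~\ref{INIT}(b) and Lemma~\ref{LS}, a tangent space has rank at most $c\tau$. Hence it meets $\fb_e$ trivially, and we project it to $V$.

(b) By Corollary~\ref{INIT}(c) it suffices to test subspaces of a fixed weight and a fixed degree in $h$. In degree $0$, set $h=0$. If $\partial H$ has rank $\sigma$, then every member of $H$ has rank at most $c\sigma$ by Lemma~\ref{DER}, and so $H$ has rank at most $c\sigma$ by Lemma~\ref{LS}.
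\end{proof}

\subsection{Descent}

\begin{lemma}\label{DESC}
Let $\fb$ be a sufficiently stable system of degree less than $e$ over $\F_p$, and let $V$ be an $\F_p$-space of forms of degree $e$. Let $0\ne H\subseteq V\otimes\overline{\F}_p$ have rank $\sigma$ relative to $\fb$ over $\overline{\F}_p$. Then some nonzero $H'\subseteq V$ has rank at most $c\sigma\dim H'/\dim H$ over $\F_p$. If $H$ is defined over $\F_p$, we may take $H'=H$.
\end{lemma}
\begin{proof}
Say $H\subseteq(\fb,S)$, with $|S|=\sigma$ and everything defined over $\F_p(\theta)$, of degree $m$. For each variable $x$ take variables $x_0,\dots,x_{m-1}$, with $x_i$ of weight $i$, and substitute $x=\sum\theta^ix_i$. A form $g$ becomes $\sum_{j<m}\theta^jg^{(j)}$, with $g^{(j)}$ over $\F_p$. If $g$ is defined over $\F_p$, let $g_j$ be the part of weight $j$ of $g(\sum x_i)$. Then $g^{(j)}-g_j$ has weight at least $m$.

We first check that the system $J=\{g_j:g\in\fb,\ j<m\}$ is homogeneously sufficiently stable. Consider a subspace $\bigoplus_j(W_j)_j$ of degree $e'$, with $W_j\subseteq\fb_{e'}$, that lies in $(J_{<e'},S')$ with $S'$ homogeneous. Write $j=e'i+b$ with $0\le b<e'$. For each variable $x$ of degree $\delta$, set $x_{\delta i}=x$, set $x_{\delta i+b}=h_x$ if $b>0$, and set the other $x_l$ to zero. Then $g_j$ becomes $g$ or $\partial g$, where $\partial$ acts on all the variables. Modulo terms of degree at least $2$ in $h$, the members of $J$ go to members of $\Delta\fb$, and each member of $S'$ survives for at most $2d$ values of $j$. Since $\Delta\fb$ is as stable as we please, $\sum\dim W_j$ is as small a multiple of $|S'|$ as we please.

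View members of $H$ as polynomials in $\theta$ of degree less than $m$ with coefficients in $V$. Let $H_j\subseteq V$ consist of $0$ and the leading coefficients of those of degree $j$. Then $H_0\subseteq\dots\subseteq H_{m-1}$ and $\sum\dim H_j=m\dim H$. If $\chi\in H$ has degree $j$ and leading coefficient $f$, then $\chi^{(m-1)}$ is $f_{m-1-j}$ plus terms of higher weight. Also $\chi^{(m-1)}$ lies in the ideal generated by the $g^{(l)}$ for $g\in\fb\cup S$. By Corollary~\ref{INIT}(a) there is a homogeneous $S_0$ with $|S_0|\le cm\sigma$ such that $f_{m-1-j}\in(J,S_0)$ for all $j$ and all $f\in H_j$.

For each $i$ with $ei<m$, make the substitution above with $b=0$. It shows that $H_{m-1-ei}$ has rank at most $\sigma_i$ over $\F_p$, where $\sigma_i$ counts the members of $S_0$ whose weight is $i$ times their degree. We have $\sum\sigma_i\le cm\sigma$ and $\sum_i\dim H_{m-1-ei}\ge m\dim H/e$. So one of these spaces serves as $H'$. If $H$ is defined over $\F_p$, they all equal $H$.
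\end{proof}

Now let $\fa$ have degree at most $e$ and be $C'$-stable, or homogeneously $C'$-stable. By Corollary~\ref{INIT}(c) and Lemma~\ref{DESC}, it is $C'/c$-stable over $\overline{\F}_p$. By Corollaries~\ref{INIT}(b) and~\ref{TAN}(a), the preimage of $Z_\tau$ has dimension at most $c\tau/C'$. If this preimage is nonzero, that bound is at most $(\tau-C)/C$ once $C'\ge2cC$. This proves Theorem~\ref{REG} in degree $e$.

\section{Proof of Theorem~\ref{FREE}}

We keep $e$ and the notion of robustness from \S4, and take $k=\overline{\F}_p$. Let $\pi(f\mid\fb)$ be the least $s$ such that $f$ is a sum of $s$ products modulo $(\fb)$. Thus $\rk(f\mid\fb)\le\pi(f\mid\fb)$.

\begin{lemma}\label{ADDITIVE}
Let $s_0,\dots,s_d>0$. Either $\pi(f\mid\fb)\le c\sum s_j$, or there are $j$ and a form $f'$ with $\deg f'\le\deg f$ such that
\[
\rk(f'\mid\fb)\ge s_j\qquad\text{and}\qquad\beta(f\mid\fb)\ge\beta(f'\mid\fb)-c(s_0+\dots+s_{j-1}).
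\]
If $\fb$ has weight zero and $f$ is homogeneous of positive weight, then so is $f'$.
\end{lemma}
\begin{proof}
If $\rk(f\mid\fb)<s_0$, then modulo $(\fb)$ we have $f=\gamma_p(f_1)$ plus at most $cs_0$ products, for some $f_1$, possibly zero. The digits of $\gamma_p(f_1)$ are nonzero multiples of digits of $f_1$, and $\pi(\gamma_p(f_1)\mid\fb)\le\pi(f_1\mid\fb)$. Use Corollary~\ref{FORMS}(a), and repeat with $f_1$.
\end{proof}

Call $\fb$ \textbf{$\bm{(\Lambda,t,T)}$-good} in a set of degrees if it is $T$-robust and $T$-free, and if
\[
\rk(f\mid\fb)\ge\Lambda s\quad\Longrightarrow\quad\beta(f\mid\fb)\ge s
\]
for all $s\in[t,T]$ and all forms $f$ of those degrees, possibly involving further variables. The next lemma says that the constant $\Lambda$ improves to one independent of $\Lambda$.

\begin{lemma}\label{IMPROVE}
For each $i\le e$ there are a constant $\Lambda_i$ and a function $F_i$ with the following properties.

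\textup{(a)} If $\deg f=i$ and $\pi(f\mid\fb)=t\ge\Lambda_i$, and $\fb$ is $(\Lambda,t,F_i(\Lambda)t)$-good in degrees less than $i$, then $\beta(f\mid\fb)\ge t/\Lambda_i$.

\textup{(b)} If $t\ge1$ and $\fb$ is $(\Lambda,t,F_i(\Lambda)t)$-good in degrees at most $i$, then every form of degree at most $i$ with $\rk(f\mid\fb)\ge\Lambda_it$ has $\beta(f\mid\fb)\ge t$.

\textup{(c)} The empty system is $(\Lambda_i,1,T)$-good in degrees at most $i$, for every $T$.
\end{lemma}
\begin{proof}
We use induction on $i$. For $i=1$, part (a) is vacuous, because $\pi$ is then $0$ or $\infty$.

\emph{Step 1: a larger good system.} Choose constants $\varepsilon_0\ll\varepsilon_1\ll\dots\ll\varepsilon_i\ll1$ and then a small $\delta>0$, all independent of $\Lambda$. Write $f$ as a sum of $t$ products modulo $(\fb)$. Apply Lemma~\ref{APPROX} to the first factors, with $\varepsilon=\varepsilon_0$, to obtain $\fs$ of degree less than $i$ with $|\fs|\le\kappa t$. Put $\fc=\fb\cup\fs$.

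If $F$ is chosen suitably, then $\fc$ is $(\Lambda',\delta t,F_{i-1}(\Lambda')t)$-good in degrees less than $i$, where $\Lambda'=c\Lambda(\kappa+1)/\delta$. Robustness follows from Lemma~\ref{ADD}, and freeness from Corollary~\ref{FORMS}(b). For the last condition, let $\rk(f'\mid\fc)\ge\Lambda's$. The forms $\chi$ of Corollary~\ref{FORMS}(b) for $\fs\cup\{f'\}$ have rank at least $\min(\Lambda's,F(\kappa)t)-d$ relative to $\fb$. Since $\fb$ is good, they have $\beta(\chi\mid\fb)\ge s+c(\kappa+1)t$. The corollary then gives $\beta(f'\mid\fc)\ge s$.

\emph{Step 2: an initial form.} Modulo $(\fb)$ and at most $c\varepsilon_0t$ products, $f$ equals $f_1(x,\fs)$ with $f_1\in(u)$. Suppose the part $g$ of $f_1$ of weight $1$ has $\pi(g\mid\fc)\le\varepsilon_1t$. As in \eqref{ORDER}, we can discard $c\varepsilon_1t$ more products and pass to $f_2\in(u)^{[2]}$, and so on. Since $f$ is not a sum of fewer than $t$ products, we arrive at an $a\le i$ such that $f$ equals $f_a(x,\fs)$ modulo $(\fb)$ and $c\varepsilon_{a-1}t$ products, and $g=\ini f_a$ has weight $a$ and $\pi(g\mid\fc)>\varepsilon_at$.

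The system $\fb\cup\{\fs-u\}$ has initial system $\fc$. Changing variables from $u$ to $u-\fs$ shows that $\beta(f_a\mid\fb\cup\{\fs-u\})=\beta(f_a(x,\fs)\mid\fb)$. So by \eqref{SEMI} and Corollary~\ref{FORMS}(a),
\begin{equation}\label{STEP2}
\beta(f\mid\fb)\ge\min\bigl(t,\beta(g\mid\fc)\bigr)-c\varepsilon_{a-1}t-c .
\end{equation}

\emph{Step 3: differentiating.} Let $g'$ be homogeneous of positive weight and degree at most $i$, with $\rk(g'\mid\fc)\ge s$, where $s$ is a fixed fraction of $t$. We claim that $\beta(g'\mid\fc)\ge s/c-c$. If $g'$ has a linear term, it can be taken as one of the variables $u$, and $\beta=\infty$.

Otherwise Lemma~\ref{DER} gives $\rk(\partial g'\mid\fc)\ge s/c$. Put $\rho=s/c'$ for a large constant $c'$. For each $j$, let $V_j$ be the space of directions $v$ in the variables $u$ of degree $j$. For some $j$, the set of $v\in V_j$ with $\rk(\partial_vg'\mid\fc)\le\rho$ has codimension greater than $\rho$. For if not, Corollary~\ref{TAN}(a) would put $\partial g'$ in the ideal generated by $\fc$, at most $d\rho$ linear forms in $h$, and $c\rho$ other forms.

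Take a generic subspace of this $V_j$ of dimension $\tau=\lfloor\rho/c''\rfloor$, with $c''$ large. Its nonzero members $v$ have $\rk(\partial_vg'\mid\fc)>\rho$. By Step~1 and part (b) for $i-1$, they have $\beta(\partial_vg'\mid\fc)\ge\rho/\Lambda_{i-1}$. By Corollary~\ref{FORMS}(b), $\fc$ together with these $\tau$ derivatives is $\rho/(2\Lambda_{i-1})$-free. The claim now follows from Lemmas~\ref{BASE} and~\ref{WEYL}.

Apply Lemma~\ref{ADDITIVE} to $g$, with $s_0\ll\dots\ll s_d$ small fixed fractions of $\varepsilon_at$. The claim gives $\beta(g\mid\fc)\ge\varepsilon_at/c-c$. With \eqref{STEP2} this proves (a), since none of these constants depends on $\Lambda$.

For (b), we may assume that $\deg f=i$. Apply Lemma~\ref{ADDITIVE} with $s_j=\Lambda\bigl(t+c(s_0+\dots+s_{j-1})\bigr)$. In the second alternative, goodness gives $\beta(f\mid\fb)\ge t$. In the first, $\pi(f\mid\fb)/t$ is at least $\Lambda_i$ and is bounded in terms of $\Lambda$, so (a) applies after we enlarge $F_i$.

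For (c), part (a) and induction settle the forms with finite $\pi$. Any other form is a nonzero combination of digits of variables, plus products. The same is then true of its digits, and Lemma~\ref{LIP} gives $\beta=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FREE} in degree $e$]
Put $\Lambda=4\Lambda_e$, let $\Lambda'$ be a large multiple of $\Lambda$, put $L=6F_e(\Lambda')$, and let $C$ be large in terms of these. We show by induction on $|\fa|$, in any number of variables, that a $(C,t)$-regular system $\fa$ of degree at most $e$ with $t\ge C$ is $t/\Lambda$-free. The theorem follows, with $C$ as its constant.

Let $\fa$ be nonempty. Put $t'=2t/\Lambda$ and $s=\lceil Lt/C\rceil+1$, and let $\fb$ be a generic subsystem of codimension $s$ in each degree. We claim that $\fb$ is $(\Lambda',t',F_e(\Lambda')t')$-good in degrees at most $e$.

If $\fb$ is empty, this is Lemma~\ref{IMPROVE}(c). Otherwise $|\fb|\le|\fa|-2$. By \eqref{GEN}, $\fb$ is $(C,Lt)$-regular, so it is $Lt/\Lambda$-free by induction. Let $t'\le n\le F_e(\Lambda')t'$ and $\rk(f\mid\fb)\ge\Lambda'n$. Lemma~\ref{ADD} with $T=3\Lambda n$ shows that $\fb\cup\{f\}$ is $(C,2\Lambda n)$-regular. By induction it is $2n$-free, so $\beta(f\mid\fb)\ge n$. This proves the claim.

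Let $\fc$ be a complement to $\fb$ in $\fa$. The forms $\chi$ of Corollary~\ref{FORMS}(b) have rank at least $t-d\ge\Lambda_et'$ relative to $\fb$. By Lemma~\ref{IMPROVE}(b), they have $\beta(\chi\mid\fb)\ge t'$. Hence $\fa$ is $(t'-cs)$-free, and $cs\le t/\Lambda$ because $C$ is large.
\end{proof}

This completes the induction, so the results of \S2 and \S4 hold in all degrees up to $d$.

\section{Proof of Theorem~\ref{HALL}, following Chevalley}

\begin{lemma}\label{PRODUCT}
Let $D=dp^M$. If $\fa$ is sufficiently stable and has basis $g_1,\dots,g_r$, then $\prod_i\gamma_{p^M-1}(g_i)\ne0$.
\end{lemma}
\begin{proof}
The product divides the product $\nu$ of the $(p-1)$st powers of all the digits of the $g_i$. Now $\nu$ spans the socle of $A(\fa)$, so up to a scalar it does not depend on the basis. Extend scalars to $\overline{\F}_p$ and take a generic flag $\fa=\fa^0\supseteq\fa^1\supseteq\cdots$, with $\fa^j$ of codimension $j$ in each degree. By Theorems~\ref{REG} and~\ref{FREE} and \eqref{GEN}, the system $\fa^j$ is $C(j+1)$-free, with $C$ as large as we please.

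In a basis adapted to the flag, let $\nu_j$ be the product of those factors of $\nu$ that do not come from $\fa^j$. Then $\deg\nu_j\le cj$ and $\nu_0=1$. Suppose that $\nu_j\ne0$ in $\Gamma_{\fa^j}$. The module $\Gamma_{\fa^{j+1}}$ is free over $A(\fa^j/\fa^{j+1})$ up to the degree of $\nu_{j+1}$, so $\nu_{j+1}\ne0$ in $\Gamma_{\fa^{j+1}}$. For large $j$ this says that $\nu\ne0$.
\end{proof}

Let $b_1,\dots,b_r\in\Z$. By Lucas' theorem, the polynomial
\[
\prod_{i=1}^r\binom{P_i-b_i-1}{p^M-1}
\]
is nonzero modulo $p$ exactly where $P_i\equiv b_i\pmod{p^M}$ for all $i$; compare \cite{Wi06}. Its leading form is nonzero by Lemma~\ref{PRODUCT}, so it does not vanish identically modulo $p$. This proves Theorem~\ref{HALL}.

\section{Tangent Pairs}

For small $p$, the derivative of an integer-valued polynomial has denominators. To apply Hensel's lemma we must therefore impose conditions on tangent vectors as well as on points.

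Let $\fa$ be a system over $\F_p$ in variables $y$. Let $\partial$ act on all the $y$, with new variables $h$. Let $\eta$ be further variables, and call a form \emph{linear} if it has degree one in $(h,\eta)$. For a system $\fl$ of linear forms, we say that the \textbf{pair} $(\fa,\fl)$ is $C$-stable if $\fa$ is $C$-stable and
\begin{equation}\label{PAIR}
H\subseteq\fl_e,\quad H\subseteq(\Delta\fa,\Delta S,\fl_{<e},S')\quad\Longrightarrow\quad|S|+|S'|\ge C\dim H,
\end{equation}
whenever $S$ is a system in $y$ of degree at most $e$ and $S'$ is a linear system of degree less than $e$.

\begin{lemma}\label{PAIRS}
For every $C$ there is $C'$ such that $\Delta\fa\cup\fl$ is $C$-stable whenever $(\fa,\fl)$ is $C'$-stable.
\end{lemma}
\begin{proof}
We use induction on the degree $e$ of the pair. By Corollary~\ref{INIT}(c), it suffices to test subspaces of degree $e$ against systems graded by the degree in $(h,\eta)$. For subspaces of $\fa_e$, set $h=\eta=0$. If a subspace of $\partial\fa_e\oplus\fl_e$ has rank $\sigma$, its projection to $\fl_e$ has dimension at most $\sigma/C'$ by \eqref{PAIR}. Let $\partial H$ be the kernel of the projection, and put $t=\rk(H\mid\fa_{<e})$. Then $t$ is finite and $t\ge C'\dim H$. It suffices to show that $t\le c\sigma$ with $c$ independent of $C'$.

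Lemma~\ref{PRICE} holds for pairs with the same proof, if forms in $y$ and linear forms are given prices $w_1\ll w'_1\ll w_2\ll w'_2\ll\cdots$. Apply it to $(\fa_{<e},\fl_{<e})$ enlarged by $t$ forms whose ideal contains $H$ modulo $(\fa_{<e})$. We obtain a pair $(\fc,\fl')$ of degree less than $e$, with $H\subseteq(\fc)$, which is so stable that $\Delta\fc\cup\fl'$ is sufficiently stable by induction. Here $\fc=\fa'\cup\fs$ with $\fa'\subseteq\fa_{<e}$, and only $ct/C'$ members of the original pair have been lost. Hence
\[
\partial H\subseteq(\Delta\fa',\fl',S_1),\qquad|S_1|\le\sigma':=\sigma+ct/C'.
\]

Let $\chi\in H\otimes\overline{\F}_p$. Suppose that $\chi\equiv f(y,\fs)$ modulo $(\fa',S_2)$, with $f\in(u)^{[a]}$ and $|S_2|\le c\sigma'$. This holds for $a=1$ with $S_2$ empty. The full derivative of $f(y,u)$ lies in the ideal generated by $\Delta\fa'$, $\Delta(\fs-u)$, $\fl'$, $S_1$ and $\Delta S_2$. Give $u$ and $h_u$ weight $1$ and all other variables weight $0$. Apply Corollary~\ref{INIT}(a), and then set to zero $\eta$ and the variables $h$ belonging to $y$. We find that the $u$-derivative of the weight $a$ part $g$ of $f$ has rank at most $c\sigma'$ relative to $\fc$. By Lemma~\ref{DER} the same is true of $g$, and \eqref{ORDER} allows us to pass from $a$ to $a+1$.

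After $e$ steps we have $\rk(\chi\mid\fa_{<e})\le c\sigma'$. Lemmas~\ref{LS} and~\ref{DESC} give $t\le c(\sigma+t/C')$. So $t\le2c\sigma$ for large $C'$.
\end{proof}

\section{Proof of Theorem~\ref{MAIN}}

By restriction of scalars we may take $K=\Q_p$. Put $\mu=\ord_p(d!)$, $M=(2d+1)\mu+1$ and $D=dp^M$. Let $F_1,\dots,F_r\in\Z_p[x_1,\dots,x_n]$ be homogeneous of positive degrees at most $d$, and let $m\geq1$.

In this section \emph{integral} means $\Z_p$-valued on $\Z_p$-points, and degrees are computed using the degrees of the variables. An integral polynomial of degree at most $d$, and each of its derivatives, has coefficients in $p^{-\mu}\Z_p$. The \emph{top part} of a polynomial assigned degree $e$ is its part of degree $e$. It is a divided power form over $\Z_p$ if the polynomial is integral.

\subsection{Models}
A \textbf{model} has variables $y=(x,z)$ and tangent variables $(h,\eta)$, where $h$ corresponds to $y$. The $x_i$ have degree $1$. Each $z$ has a value in $\Q_p[x]$ that vanishes at $0$, and the polynomials $F_i/p^m$ are among these values. The value of each $h$ is the differential of the corresponding value of $y$, and each $\eta$ has a polynomial $1$-form as its value. A \emph{relation} is an integral polynomial that vanishes on the values. For each $e\le d$, the model includes the following relations of degree at most $e$.
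\begin{itemize}
\item A column $E=G-A_ez^{(e)}$, where $z^{(e)}$ lists the $z$ of degree $e$, and $G$ involves only $x$ and the $z$ of lower degree.
\item For each entry $E$, a linear relation $\widehat E$ whose top part is $\partial$ of the top part of $E$.
\item A column $R=G'-B_e\eta^{(e)}$ of linear relations, where $\eta^{(e)}$ lists the $\eta$ of degree $e$, and these do not occur in $G'$.
\end{itemize}
The matrices $A_e$ and $B_e$ are square and nonsingular. The \textbf{cost} is
\[
\sum_e\bigl(w_e\ord_p\det A_e+w'_e\ord_p\det B_e\bigr),
\]
where $1=w_1\ll w'_1\ll w_2\ll\cdots$ are constants.

A relation $E$ of degree $e$ can always be given a partner $\widehat E$ at cost at most $\mu w'_{e-1}$. Indeed, choose an integral linear $\widehat E_0$ with the required top part. Then $\partial E-\widehat E_0$ has degree less than $e$, and it is zero if $e=1$. Adjoin a variable $\eta$ of degree $e-1$ with this value and with the relation $p^\mu(\partial E-\widehat E_0-\eta)$, and put $\widehat E=\widehat E_0+\eta$.

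In particular, the relations $F_i-p^mz_i$ give a model of cost at most $r(w_dm+\mu w_d')$. Take a model of least cost. Let $\fa$ and $\fl$ be the systems of top parts, modulo $p$, of the relations $E$ and $R$.

\begin{lemma}\label{MINIMAL}
For any given $C$, the constants $w_e,w'_e$ can be chosen so that the pair $(\fa,\fl)$ is $C$-stable.
\end{lemma}
\begin{proof}
Suppose that $H\subseteq\fa_e$ lies in $(\fa_{<e},S)$, with $|S|<C\dim H$. Lift a basis of $S$ to integral polynomials $\tilde s$ vanishing at $0$, and adjoin variables $z_s$ with relations $\tilde s-pz_s$. After a change of basis, $\dim H$ of the relations $E$ lift a basis of $H$. For each of these we can write
\[
E-\sum\binom{E'}{a}b=pE_1+E_2 .
\]
Here the $E'$ are relations of lower degree, $a\ge1$, and $b$, $E_1$, $E_2$ are integral. All terms have degree at most $e$ and vanish at $0$, and $\deg E_2<e$. If $e=1$, then $E_2=0$. Otherwise adjoin a variable $z'$ of degree $e-1$ with the relation $E_2-pz'$. Replace $E$ by $E_1+z'$, which divides a row of $A_e$ by $p$. Finally, give every new relation a partner. The cost changes by at most $\dim H$ times $-w_e+(C+2)(w_{e-1}+\mu w'_{e-1})$, which is negative.

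Suppose next that \eqref{PAIR} fails. Adjoin the $z_s$ as before, with partners, and adjoin a variable $\eta_s$ with relation $\tilde s-p\eta_s$ for a linear lift of each basis element of $S'$. From each $R$ lifting a basis element of $H$, subtract a suitable integral combination of the $\binom{E'}a$, the $\widehat E'$, and the relations $R'$ of lower degree. None of these terms involves $\eta^{(e)}$, and the result is $pR_1+R_2$ with $\deg R_2<e$. Adjoin $\eta'$ with the relation $R_2-p\eta'$, and replace $R$ by $R_1+\eta'$. The cost changes by at most $\dim H$ times $-w'_e+(C+1)(w_e+(\mu+1)w'_{e-1})$, which is again negative.
\end{proof}

By Lemma~\ref{PAIRS}, we may assume that $\Delta\fa\cup\fl$ is as stable as we please. In particular it is $d$-free.

\subsection{An approximate zero}
Let $L\subseteq\Z_p^n$ be the lattice of points $x$ at which the variables $z$ of degree $1$ have integral values. Its index is at most $p^v$, where $v\le r(w_dm+\mu w'_d)$. Put $s=\lfloor v/n\rfloor+1$. Then $L\not\subseteq p^s\Z_p^n$, so some nonzero homomorphism $L\to\F_p$ vanishes on $L\cap p^s\Z_p^n$. The relations $E$ of degree $1$ are independent modulo $p$ and cut out $L$. So this homomorphism is induced by an integral linear form $\ell$ in the $y$ of degree $1$, which is independent of them modulo $p$. Adjoining $\ell$ to $\Delta\fa\cup\fl$ lowers the stability constant by at most $1$.

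Let $Q_1,\dots,Q_N$ list the relations $\widehat E$ and $R$. By Lemma~\ref{PRODUCT}, the integral polynomial
\[
\binom{\ell-2}{p-1}\prod_E\binom{E-1}{p^M-1}\prod_{j=1}^N\binom{Q_j}{p-1}
\]
has nonzero leading form, and this form has degree $(p-1)N$ in the tangent variables. Expand the polynomial in products of binomial coefficients in the tangent variables. Some coefficient of total order $(p-1)N$ is nonzero modulo $p$ at an integral point $y_0$. At this point $\ell\equiv1\pmod p$, and $E\equiv0\pmod{p^M}$ for all $E$. Moreover $\prod_j\gamma_{p-1}(Q_j(y_0))\ne0$ modulo $p$, so the linear forms $Q_j(y_0)$ are independent modulo $p$.

\subsection{Lifting}
Over $\Q_p$, the relations of the model, together with $x$ and the corresponding $h$, are obtained from the variables by a triangular change of coordinates that respects degrees. By $d$-freeness, the products of binomial coefficients in the relations with suitable integral polynomials form a $\Z_p$-basis in each degree up to $d$. It follows that every linear relation of degree at most $d$ is an integral combination of the $\widehat E$, the $R$ and the $\binom Ea$, using only terms of no greater degree.

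Apply this to $p^\mu(\partial E-\widehat E)$, which has degree less than that of $E$, and evaluate at $y_0$. Let $J$ be the Jacobian matrix of the relations $E$ at $y_0$. On the integral tangent vectors $(h,\eta)$ with $R(y_0)=0$ we get
\[
Jh\equiv(1+p^{-\mu}U)\,\widehat E(y_0)\pmod{p^{M-2\mu}},
\]
where $U$ is integral and strictly triangular with respect to degree, so that $U^d=0$. The map $\widehat E(y_0)$ is surjective on these vectors, and $M-2\mu>d\mu$. Hence there is an integral matrix $X$ with $JX=p^{d\mu}I$.

Put $b=(d+1)\mu+1$, so that $M=b+d\mu$ and $2b-\mu=M+1$. Then
\[
E(y_0+p^bX\zeta)=E(y_0)+p^M\zeta+p^{M+1}\Psi(\zeta),
\]
where $\Psi$ has coefficients in $\Z_p$. By Hensel's lemma this vanishes for some integral $\zeta$.

We have found an integral point $y=(x,z)\equiv y_0\pmod p$ at which every $E$ vanishes. The relations determine $z$ from $x$, so $F_i(x)\equiv0\pmod{p^m}$ for all $i$. Also $x\notin p^s\Z_p^n$, because $\ell(y)\not\equiv0\pmod p$. Dividing $x$ by a power of $p$, we obtain a primitive vector $x'$ with
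\[
\ord_pF_i(x')\ge m-\frac{dv}n\ge m\Bigl(1-\frac{dw_dr}n\Bigr)-\frac{d\mu w'_dr}n\qquad(1\le i\le r).
\]
If $n>dw_dr$, the right side tends to infinity with $m$. The primitive vectors form a compact set, so the $F_i$ have a common primitive zero. This proves Theorem~\ref{MAIN} with $C(d,p)=dw_d$. \qed

\end{document}
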